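\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hopf}{\mathrm{Hopf}}

\begin{document}

\title{Theta Graph and Configuration Spaces of Lens Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that two three-dimensional lens spaces are homeomorphic if their configuration spaces of $n$ points, ordered or unordered, are homotopy equivalent for a single $n\geq 2$. The proof expresses the Massey products of the universal cover through the theta graph of perturbative Chern-Simons theory. We deduce that the homotopy type of the ordered configuration space determines every closed orientable prime three-manifold.
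\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold and let $n\geq 2$. Write $F_n(M)$ for the space of ordered $n$-tuples of distinct points of $M$, and $B_n(M)$ for its quotient by the symmetric group.

If $M$ is $2$-connected, Levitt \cite{Le} showed that the homotopy type of $F_2(M)$ depends only on that of $M$. For smooth simply connected manifolds, the real homotopy type of $F_n(M)$ is a homotopy invariant by work of Campos and Willwacher \cite{CW} and Idrissi \cite{Id}. Longoni and Salvatore \cite{LS} discovered that invariance fails in general. The lens spaces $L(7,1)$ and $L(7,2)$ are homotopy equivalent, but Massey products on the universal covers distinguish their configuration spaces.

This example left open whether configuration spaces distinguish \emph{all} lens spaces up to homeomorphism. Miller \cite{Mi} computed Massey products for general lens spaces. Evans-Lee and Saveliev \cite{ES} studied the question for $n=2$, and obtained obstructions from Massey products and Cheeger-Simons characters. To our knowledge the general question has remained open. One difficulty is that a homotopy equivalence acts on $H^2$ of the universal cover through a unit of a quotient of an integral group ring, and there are usually infinitely many such units.

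In this paper we answer the question. If $L$ and $L'$ are three-dimensional lens spaces, and $F_n(L)\simeq F_n(L')$ or $B_n(L)\simeq B_n(L')$ for some $n\geq2$, then $L$ and $L'$ are homeomorphic (Theorem \ref{main} and Corollary \ref{unordered}).

Our method comes from Iacovino's treatment of Chern-Simons theory at a non-acyclic connection \cite{Ia}. There a propagator is specified only by its differential and by its restriction to the boundary of the two-point configuration space. The relations among Feynman integrals come from Stokes' theorem, and the integrals are viewed as generalized Massey products. Propagators of this kind go back to Kontsevich \cite{Ko}; see also \cite{BC} and \cite{KT}. We apply this to the flat line bundles on a lens space. Stokes' theorem shows that a Massey product is a difference of two values $\Theta(k,l)-\Theta(l,m)$ of the theta graph, and the freedom in the choice of the propagator lets us evaluate $\Theta$ in closed form.

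The theta graph is symmetric in its three edges, and this symmetry forces the unit to be trivial. What remains is the product of two cyclic orders on $\Z/p$. A theorem of Gallai \cite{Ga} recovers the lens space from it.

We then pass to other three-manifolds. If $M$ and $N$ are closed and orientable, $M$ is prime, and $F_n(M)\simeq F_n(N)$ for some $n\geq 2$, then $M$ and $N$ are homeomorphic (Theorem \ref{prime}). We do not settle the case in which both manifolds are non-trivial connected sums.

\section{Massey products}

This section fixes the notation and collects the elementary facts about the universal covers. Cohomology has complex coefficients unless we say otherwise.

Let $a,b,c\in H^2(X)$ be represented by closed forms $\omega_a,\omega_b,\omega_c$, and suppose that $\omega_a\omega_b=d\lambda_{ab}$ and $\omega_b\omega_c=d\lambda_{bc}$. The Massey product is the coset
$$ \langle a,b,c\rangle=[\lambda_{ab}\,\omega_c-\omega_a\,\lambda_{bc}]+aH^3(X)+cH^3(X)\subset H^5(X). $$
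It is natural, and it is preserved by homotopy equivalences.

Let $G=\Z/p$ and $\zeta=e^{2\pi\ii/p}$. Given units $q_1,q_2$ modulo $p$, let $j\in G$ act on $S^3\subset\C^2$ by
$$ g_j(z_1,z_2)=(\zeta^{q_1j}z_1,\zeta^{q_2j}z_2). $$
The quotient is the lens space $L=L(p;q_1,q_2)$. Its homeomorphism type does not change if we exchange $q_1$ and $q_2$, change the sign of one of them, or multiply both by a unit. We identify $(z_1,z_2)$ with the quaternion $z_1+z_2\mathbf{j}$.

The space
$$ X_n=\{(x_1,\dots,x_n)\in (S^3)^n \mid x_s\notin Gx_r \text{ for } r\neq s\} $$
is the complement of finitely many submanifolds of codimension three. Hence it is the universal cover of $F_n(L)$, with deck group $G^n$. In particular the homotopy type of $F_n(L)$ determines $p$. For $p\leq 4$ there is only one lens space, so until the end of Section \ref{invariance} we assume $p\geq5$.

For $r<s$ let $\pr_{rs}:X_n\to X_2$ be the projection. Let $v\in H^3(X_2)$ be the pull-back of the generator of $H^3(S^3;\Z)$ by the first coordinate. A class $a\in H^2(X_2)$ has periods $a_j$, for $j\in G$, on the small spheres in which the second point goes around $g_jx_1$. Put
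$$ I=\{a\in\Z^G\mid \textstyle\sum_j a_j=0\},\qquad I_\C=I\otimes\C . $$
The lattice $I$ is spanned by the vectors $e_{ij}=\delta_i-\delta_j$. The characters $\chi_k(j)=\zeta^{kj}$ with $k\neq0$ form an orthogonal basis of $I_\C$.

\begin{lemma}\label{cohomology}
\begin{enumerate}
\item The periods identify $H^2(X_2;\Z)$ with $I$, and
$$H^*(X_2)=\C\oplus I_\C\oplus\C v\oplus vI_\C .$$
\item The map $\pr_{rs}^*$ is injective, and $\pr_{rs}^*v$ spans $H^3(X_n)$.
\item The eigenspaces of $G^n$ in $H^2(X_n)$ with non-trivial character are the lines spanned by the classes $\pr_{rs}^*\chi_k$, for $r<s$ and $k\neq 0$. The character of such a line is $h\mapsto\zeta^{k(h_s-h_r)}$. The integral classes in $\pr_{rs}^*I_\C$ are those of $\pr_{rs}^*I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projections $X_n\to S^3$ and $\pr_{rs}$ have sections, obtained by adding points $x_re^{t\ii}$ with small $t>0$. The fiber of $X_n\to S^3$ is an iterated fibration of wedges of $2$-spheres, so its cohomology is even. For $n=2$ the fiber is $S^3$ minus $p$ points. Statements (1) and (2) follow from the Wang sequence.

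Since $(S^3)^n$ is $2$-connected, $H_2(X_n;\Z)$ is generated by the meridians of the submanifolds $x_s=g_jx_r$. So the periods embed $H^2(X_n;\Z)$ in $\bigoplus_{r<s}\Z^G$. An element $h\in G^n$ acts on the summand $(r,s)$ by translation by $h_s-h_r$. The class $\pr_{rs}^*a$ has periods $a$ in this summand and $0$ in the others. This gives (3).
\end{proof}

\section{Theta graph}

In this section we compute the Massey products of $X_2$. For a small $\varrho>0$ we replace $X_2$ by its compact deformation retract
$$ C=\{(x,y)\in S^3\times S^3\mid \mathrm{dist}(y,g_jx)\geq\varrho \text{ for all } j\in G\}. $$
It is a model for the universal cover of the blow-up of $L\times L$ along the diagonal. Its boundary components are
$$ \partial_jC=\{(x,g_j(xe^{\varrho\nu}))\mid x\in S^3,\ \nu\in S^2\}\cong S^3\times S^2, $$
where $S^2$ is the sphere of unit imaginary quaternions. The maps $(x,y)\mapsto(x,g_jy)$ preserve orientation. So we can orient $C$ in such a way that each $\partial_jC$ has the product orientation.

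Let $\eta$ be the area form of $S^2$ with total mass one. Let $s_j:S^3\to\partial_jC$ be the section $\nu=\ii$. Then $s_j^*\eta=0$ and $\int_{\partial_jC}va=a_j$. In particular, a class in $H^5(C)$ is determined by its integrals over the boundary components.

\subsection{Propagator}

As in \cite{Ia}, we prescribe the propagator only on the boundary.

\begin{lemma}\label{propagator}
There is a linear map $a\mapsto\omega_a$ from $I_\C$ to the closed $2$-forms on $C$ such that $\omega_a$ represents $a$ and
\begin{equation}\label{boundary}
\omega_a|_{\partial_jC}=a_j\,\eta .
\end{equation}
Define
$$ T(a,b,c)=\int_C\omega_a\,\omega_b\,\omega_c . $$
If $d\lambda_{ab}=\omega_a\omega_b$ and $Q_j(\lambda_{ab})=\int_{S^3}s_j^*\lambda_{ab}$, then
\begin{equation}\label{stokes}
T(a,b,c)=\sum_j c_j\,Q_j(\lambda_{ab}),
\end{equation}
\begin{equation}\label{face}
\int_{\partial_jC}(\lambda_{ab}\,\omega_c-\omega_a\,\lambda_{bc})=c_j\,Q_j(\lambda_{ab})-a_j\,Q_j(\lambda_{bc}).
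\end{equation}
\end{lemma}

\begin{proof}
Choose closed representatives for a basis of $I$. The class of $\eta$ spans $H^2(S^3\times S^2)$, so each representative differs from (\ref{boundary}) by an exact form on $\partial C$. Extend a primitive of this form to $C$ and subtract its differential.

Since $\eta^2=0$, the restriction of $\lambda_{ab}$ to $\partial_jC$ is closed. Therefore $\int_{\partial_jC}\lambda_{ab}\,\eta=Q_j(\lambda_{ab})$. This gives (\ref{face}), and together with Stokes' theorem it gives (\ref{stokes}).
\end{proof}

The primitives $\lambda_{ab}$ exist because $H^4(C)=0$. Adding a multiple of the volume form of the first factor to $\lambda_{ab}$ adds the same constant to all the $Q_j(\lambda_{ab})$.

Up to exact terms, $\omega_{\chi_k}$ is the propagator of a non-trivial flat line bundle on $L$, and $T$ is the theta graph. The trivial bundle is not acyclic. Its propagator is not closed, and its cohomology contributes the class $v$, which is the source of the indeterminacy of the Massey products.

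\subsection{Evaluation}

Write $[x]\in\{0,\dots,p-1\}$ for the residue of $x$. For a unit $q$ and distinct $h,i,j\in G$, put $\epsilon_q(h,i,j)=1$ if $[q(i-h)]<[q(j-h)]$, and $\epsilon_q(h,i,j)=-1$ otherwise. Put $\epsilon_q=0$ if two arguments coincide. Thus $\epsilon_q$ is the cyclic order of the points $\zeta^{qj}$ on the circle. The function
$$ \sigma=\epsilon_{q_1}\epsilon_{q_2} $$
is symmetric in its three arguments and invariant under translation. Define
$$ T_\sigma(a,b,c)=\sum_{h,i,j}\sigma(h,i,j)\,a_hb_ic_j . $$
Let $\kappa=\pm1$ be the Hopf invariant of the Hopf map $u\mapsto u^{-1}\ii u$.

\begin{lemma}\label{gauss}
For $i\neq j$ there is a smooth map $\Phi:C\to S^2$ such that $\Phi^*\eta$ represents $\pm e_{ij}$ and
$$ \Hopf(\Phi\circ s_h)=\kappa\,\frac{1+\sigma(i,j,h)}{2}\qquad\text{for } h\neq i,j . $$
\end{lemma}

\begin{proof}
For distinct points $u,u',y\in S^3$ put
$$ V(u,u',y)=\frac{y-u}{|y-u|^2}-\frac{u'-u}{|u'-u|^2}. $$
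Both fractions have scalar product $-1/2$ with $u$, and inversion is injective. So $V$ is a non-zero tangent vector to $S^3$ at $u$. Let $\Phi(x,y)$ be the direction of the imaginary quaternion $u^{-1}V(u,u',y)$, where $u=g_ix$ and $u'=g_jx$.

As $y$ tends to $u$, the direction of $V$ approaches that of $y-u$. Hence $\Phi$ has degree $\pm1$ on the sphere around $g_ix$. For $h\neq i,j$ the map extends over the tube $\mathrm{dist}(y,g_hx)\leq\varrho$, so the degree on the sphere around $g_hx$ is zero. The periods add up to zero, and therefore $\Phi^*\eta$ represents $\pm e_{ij}$.

By the same extension, $\Phi\circ s_h$ has the same Hopf invariant as the direction of $u^{-1}W(u)$, where
$$ W(u)=V(u,\,g_{j-i}u,\,g_{h-i}u). $$
This is a nowhere vanishing vector field on $S^3$, invariant under the diagonal torus of $U(2)$. If $y=e^{\ii\theta}u$ with $0<\theta<2\pi$, then
$$ \frac{y-u}{|y-u|^2}=\Big(-\frac12+\frac{\ii}{2}\cot\frac\theta2\Big)u . $$
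So on the circle $z_2=0$ the field $W$ is a positive multiple of $-\epsilon_{q_1}(i,j,h)\,(\ii z_1,0)$. On the circle $z_1=0$ it is a positive multiple of $-\epsilon_{q_2}(i,j,h)\,(0,\ii z_2)$.

A continuous invariant vector field is the same as a vector field along the arc $\{(\cos t,\sin t)\mid 0\leq t\leq\pi/2\}$ whose values at the two ends are tangent to the two circles. Since $\R^3\setminus0$ is simply connected, the two signs above determine the homotopy class of $W$ among nowhere vanishing fields. Thus $W$ is homotopic to $\pm(\ii z_1,\ii z_2)=\pm\ii u$ if $\sigma(i,j,h)=1$, and to $\pm(\ii z_1,-\ii z_2)=\pm u\ii$ if $\sigma(i,j,h)=-1$. In the first case $u^{-1}W$ is homotopic to $\pm u^{-1}\ii u$, whose Hopf invariant is $\kappa$ for either sign. In the second case it is homotopic to a constant.
\end{proof}

\begin{proposition}\label{theta}
There are numbers $d_j$ such that, for $a,b,c\in I_\C$,
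$$ T(a,b,c)=\frac{\kappa}{4}\,T_\sigma(a,b,c)+\sum_jd_j\,a_jb_jc_j . $$
\end{proposition}

\begin{proof}
Fix $i\neq j$. Let $\omega=\pm\Phi^*\eta$ be the representative of $e=e_{ij}$ given by Lemma \ref{gauss}, and write $\omega_e=\omega+d\xi$. Since $\omega^2=0$, the form $\lambda=2\xi\,\omega+\xi\,d\xi$ is a primitive of $\omega_e^2$. By (\ref{boundary}) we have $s_h^*\omega=-s_h^*d\xi$. Whitehead's integral formula for the Hopf invariant then gives
$$ Q_h(\lambda)=-\int_{S^3}s_h^*(\xi\,d\xi)=-\Hopf(\Phi\circ s_h). $$
If $c\in I_\C$ and $c_i=c_j=0$, it follows from (\ref{stokes}) that
$$ T(e,e,c)=-\frac\kappa2\sum_h\sigma(i,j,h)\,c_h=\frac\kappa4\,T_\sigma(e,e,c). $$

So the symmetric trilinear form $U=T-\frac\kappa4T_\sigma$ satisfies
$$ U(e_{ij},e_{ij},c)=d_{ij}\,c_i+d_{ji}\,c_j $$
for all $c\in I_\C$ and some numbers $d_{ij}$. In $\mathrm{Sym}^2I_\C$ we have $2e_{ij}e_{ih}=e_{ij}^2+e_{ih}^2-e_{jh}^2$. For distinct $i,j,h,h'$ this gives
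$$ 2\,U(e_{ij},e_{ih},e_{ih'})=d_{ij}+d_{ih}. $$
The left side is symmetric in $h$ and $h'$, so $d_{ih}=d_i$ does not depend on $h$. The squares $e_{ij}^2$ span $\mathrm{Sym}^2I_\C$. Hence $U(a,b,c)=\sum_jd_ja_jb_jc_j$.
\end{proof}

For $k,l,k+l\neq0$ in $G$ define
$$ \Theta(k,l)=\sum_{h,i}\sigma(h,i,0)\,\zeta^{kh+li}. $$
Call a triple $(k,l,m)$ \emph{admissible} if $k$, $l$, $m$, $k+l$, $l+m$ and $k+l+m$ are all non-zero.

\begin{theorem}\label{main}
For an admissible triple we have in $H^5(X_2)$
\begin{equation}\label{massey}
\langle\chi_k,\chi_l,\chi_m\rangle=\frac\kappa4\big(\Theta(k,l)-\Theta(l,m)\big)\,v\chi_{k+l+m}+\C\,v\chi_k+\C\,v\chi_m .
\end{equation}

If $L$ and $L'$ are lens spaces and $F_n(L)$ is homotopy equivalent to $F_n(L')$ for some $n\geq2$, then $L$ and $L'$ are homeomorphic.
\end{theorem}

\begin{proof}[Proof of (\ref{massey})]
By Proposition \ref{theta} and translation invariance,
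$$ T(\chi_k,\chi_l,c)=\sum_jc_j\Big(\frac\kappa4\Theta(k,l)+d_j\Big)\zeta^{(k+l)j}\qquad\text{for all } c\in I_\C . $$
Compare this with (\ref{stokes}). After adding a constant to all the $Q_j$, we may assume that
$$ Q_j(\lambda_{\chi_k\chi_l})=\Big(\frac\kappa4\Theta(k,l)+d_j\Big)\zeta^{(k+l)j}, $$
and similarly for the pair $(l,m)$. In (\ref{face}) the terms with $d_j$ cancel. What remains is $\frac\kappa4(\Theta(k,l)-\Theta(l,m))\,\zeta^{(k+l+m)j}$.
\end{proof}

For an admissible triple, $k+l+m$ differs from $k$ and from $m$. So the coefficient of $v\chi_{k+l+m}$ in (\ref{massey}) is not affected by the indeterminacy. The second part of the theorem is Proposition \ref{equivalence} below.

\begin{corollary}\label{unordered}
If $B_n(L)$ is homotopy equivalent to $B_n(L')$ for some $n\geq2$, then $L$ and $L'$ are homeomorphic.
\end{corollary}

\begin{proof}
The group $\pi_1B_n(L)=G^n\rtimes S_n$ determines $p$, so we may assume $p\geq5$. It suffices to show that $G^n$ is its largest abelian normal subgroup, because the equivalence then lifts to $F_n$.

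Let $E_1,\dots,E_n$ be the standard generators of $G^n$. Suppose that an abelian normal subgroup contains an element $\gamma$ whose permutation $\tau$ moves an index $r$. The subgroup contains the commutator $E_{\tau(r)}-E_r$ of $\gamma$ and $E_r$, which must therefore be fixed by $\tau$. Comparing the coefficients of $E_{\tau(r)}$ gives $1\equiv-1 \pmod p$, a contradiction.
\end{proof}

\section{Invariance}\label{invariance}

\subsection{Cotangents}

Put $c_k=\cot(\pi[q_1^{-1}k]/p)$ and $\bar c_k=\cot(\pi[q_2^{-1}k]/p)$.

\begin{lemma}\label{cotangent}
If $k,l,m$ are non-zero and $k+l+m=0$, then
\begin{equation}\label{formula}
\Theta(k,l)=(c_k+c_l+c_m)(\bar c_k+\bar c_l+\bar c_m)-c_k\bar c_k-c_l\bar c_l-c_m\b\bar c_m .
\end{equation}
In particular $\Theta(k,l)$ is real and symmetric in $k,l,m$. If $q_1=\pm q_2$, then $\Theta$ is constant. Otherwise
$$\Theta(q_2,q_1)>0>\Theta(-q_2,q_1).$$
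\end{lemma}

\begin{proof}
Let $\beta(x)=1-2[x]/p$ for $x\neq0$, and $\beta(0)=0$. Then
$$ \epsilon_q(h,i,j)=\beta(q(i-h))+\beta(q(j-i))+\beta(q(h-j)), $$
$$ \sum_x\beta(qx)\,\zeta^{kx}=\ii\cot(\pi[q^{-1}k]/p). $$
Expand $p\,\Theta(k,l)=T_\sigma(\chi_k,\chi_l,\chi_m)$ into nine terms. The three terms in which both factors involve the same pair of indices vanish, by summation over the third index. The term $\beta(q_1(i-h))\,\beta(q_2(j-i))$ gives $p\,(-\ii c_k)(\ii\bar c_m)=p\,c_k\bar c_m$. The remaining five give the other mixed products. This proves (\ref{formula}).

The addition formula for the cotangent says that $c_kc_l+c_lc_m+c_mc_k=1$. Equivalently,
$$ (c_k+c_l+c_m)^2=c_k^2+c_l^2+c_m^2+2 . $$
If $q_1=\pm q_2$, this gives $\Theta=\pm2$. In general, by the Cauchy-Schwarz inequality, $\Theta(k,l)$ has the sign of $(c_k+c_l+c_m)(\bar c_k+\bar c_l+\bar c_m)$.

The sum $c_k+c_l+c_m$ is positive if the three residues $[q_1^{-1}k]$, $[q_1^{-1}l]$, $[q_1^{-1}m]$ add up to $p$, since the three angles are then those of a triangle. It is negative if they add up to $2p$. The same holds for $\bar c$.

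Now let $q_1\neq\pm q_2$ and $l=q_1$. One of the residues for $c$ is $1$, so they add up to $p$. One of the residues for $\bar c$ is $[q_2^{-1}q_1]\in\{2,\dots,p-2\}$. These residues add up to $p$ when $k=q_2$ and to $2p$ when $k=-q_2$.
\end{proof}

\subsection{Cyclic orders}

A \emph{module} of a graph is a set $Y$ of vertices such that each vertex outside $Y$ is adjacent to all of $Y$ or to none of $Y$. It is non-trivial if it has at least two elements and is not the whole vertex set. A graph and its complement have the same modules. We use the following theorem of Gallai \cite{Ga}: \emph{in a finite graph without non-trivial modules, any two transitive orientations are equal or opposite.}

\begin{lemma}\label{orders}
Suppose that $q_1\neq\pm q_2$ and $\epsilon_{q_1}\epsilon_{q_2}=\pm\epsilon_{q_1'}\epsilon_{q_2'}$. Then $(q_1',q_2')$ equals $(q_1,q_2)$ up to order and signs.
\end{lemma}

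\begin{proof}
Since $\epsilon_{-q}=-\epsilon_q$, we may assume that the sign is $+$. Order $G\setminus0$ by $i<_qj$ if $[qi]<[qj]$. This order determines $q$, because its least element is $q^{-1}$. Let $\mathcal G$ be the graph on $G\setminus0$ in which $i$ and $j$ are adjacent when $\sigma(0,i,j)=-1$, that is, when $<_{q_1}$ and $<_{q_2}$ disagree on them. The order $<_{q_1}$ induces transitive orientations of $\mathcal G$ and of its complement. So does $<_{q_1'}$.

Suppose that $\mathcal G$ has no non-trivial module. By Gallai's theorem, $<_{q_1'}$ agrees with $<_{q_1}$ or with its reverse on all edges, and likewise on all non-edges. The four possibilities are the orders $<_{\pm q_1}$ and $<_{\pm q_2}$. Hence $q_1'\in\{\pm q_1,\pm q_2\}$, and cancelling $\epsilon_{q_1'}$ from the hypothesis identifies $q_2'$.

It remains to rule out a module $Y$ with $2\leq|Y|\leq p-2$. Let $Z=G\setminus Y$, so that $0\in Z$. The product of the values of $\sigma$ on the four triples in a four-element set is $1$, because for ordered triples this holds for each of the two cyclic orders. If $y,y'\in Y$ and $z\in Z\setminus0$, we have $\sigma(0,y,z)=\sigma(0,y',z)$, and hence $\sigma(y,y',z)=\sigma(y,y',0)$. So $\sigma(y,y',\cdot)$ is constant on $Z$. In other words:
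\begin{quote}
$(*)$ a pair in $Y$ separates a pair in $Z$ for the cyclic order $\epsilon_{q_1}$ if and only if it does so for $\epsilon_{q_2}$.
\end{quote}

Two points of $Y$ lie in the same maximal cyclic interval contained in $Y$ exactly when they separate no pair in $Z$. By $(*)$, these maximal intervals are the same for the two cyclic orders. The same is true with $Y$ and $Z$ exchanged.

Let $J$ be one of these common intervals, so that $|J|\leq p-2$. Since $J$ is an interval for $\epsilon_{q_2}$, the set $J\setminus(J+q_2^{-1})$ has exactly one element. On the other hand, $q_1J$ is an ordinary interval of $\Z/p$. If it has at least two elements, its translate by $q_1q_2^{-1}\neq0,\pm1$ misses at least two of them. Therefore $|J|=1$.

Thus $Y$ and $Z$ alternate in both cyclic orders. In particular $p$ is even and $|Z|\geq3$. Take $z\in Z$, with neighbours $y,y'$ for $\epsilon_{q_1}$. The pair $y,y'$ separates $z$ from all other points of $Z$. By $(*)$ it does so for $\epsilon_{q_2}$ as well, and by alternation $y$ and $y'$ are also the neighbours of $z$ for $\epsilon_{q_2}$. This means that $q_1^{-1}=\pm q_2^{-1}$, a contradiction.
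\end{proof}

\subsection{Homotopy equivalences}

\begin{proposition}\label{equivalence}
Let $L=L(p;q_1,q_2)$ and $L'=L(p;q_1',q_2')$. If there is a homotopy equivalence $F_n(L)\to F_n(L')$ for some $n\geq2$, then $L$ and $L'$ are homeomorphic.
\end{proposition}

\begin{proof}
We mark with a prime the objects attached to $L'$. Lift the equivalence to $f:X_n\to X_n'$. This map is equivariant with respect to an automorphism of $G^n$.

\emph{Step 1: comparison of the Massey products.}
By Lemma \ref{cohomology}(3), $f^*$ sends $\pr_{12}^*\chi_1$ to a multiple of some $\pr_{rs}^*\chi_w$. The two characters of $G^n$ have the same order, so $w$ is a unit. Multiplying $(q_1,q_2)$ by $w^{-1}$ relabels $G$ so that $w=1$. An automorphism of $G^n$ respects powers of characters. Hence
$$ f^*\pr_{12}^*\chi_k=u_k\,\pr_{rs}^*\chi_k\qquad(k\neq0) $$
for some $u_k\in\C^\times$. Again by Lemma \ref{cohomology}(3), the map $u:\chi_k\mapsto u_k\chi_k$ is an automorphism of the lattice $I$. In particular
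\begin{equation}\label{unit}
u_{-k}=\overline{u_k},\qquad \prod_{k\neq0}|u_k|=1 .
\end{equation}
By Lemma \ref{cohomology}(2), $f^*\pr_{12}^*v'=t\,\pr_{rs}^*v$ for some real $t\neq0$.

The same statement shows that the pull-back of (\ref{massey}) to $X_n$ has no additional indeterminacy, and that the classes $\pr_{rs}^*(v\chi_k)$ are linearly independent. Since $f^*$ preserves Massey products, every admissible triple satisfies
\begin{equation}\label{comparison}
\frac{u_ku_lu_m}{u_{k+l+m}}\,\big(\Theta(k,l)-\Theta(m,l)\big)=t\,\big(\Theta'(k,l)-\Theta'(m,l)\big).
\end{equation}

For fixed $l$ and $k\neq0,-l$, write $k^*=-k-l$. By Lemma \ref{cotangent},
\begin{equation}\label{symmetry}
\Theta(k^*,l)=\Theta(k,l),\qquad\Theta'(k^*,l)=\Theta'(k,l).
\end{equation}
If $k,m\neq0,-l$, then $(k,l,m)$ is admissible unless $m=k^*$. So (\ref{comparison}) and (\ref{symmetry}) show that $\Theta(\cdot,l)$ is constant if and only if $\Theta'(\cdot,l)$ is constant. By Lemma \ref{cotangent}, $q_1=\pm q_2$ if and only if $q_1'=\pm q_2'$. In that case both manifolds are homeomorphic to $L(p;1,1)$. From now on we assume $q_1\neq\pm q_2$ and $q_1'\neq\pm q_2'$.

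\emph{Step 2: the unit is trivial.}
Fix $l=q_1$, and put $y_k=\log|u_k|$. By (\ref{unit}), $y_{-k}=y_k$. Let $k\neq0,-l$. By Lemma \ref{cotangent} there is $m\neq0,-l$ with $\Theta(m,l)\neq\Theta(k,l)$. Then $m\neq k,k^*$, so the four triples
$$ (k,l,m),\quad(k^*,l,m^*),\quad(k^*,l,m),\quad(k,l,m^*) $$
are admissible. Their sums are $k+l+m$, $-(k+l+m)$, $m-k$ and $k-m$. By (\ref{symmetry}), the differences of $\Theta$ and of $\Theta'$ in (\ref{comparison}) are the same for all four triples, and they are not zero. Hence the factor in front is the same for all four. Taking absolute values for the first two triples, and then for the last two, we get
$$ y_k+y_m=y_{k^*}+y_{m^*},\qquad y_{k^*}+y_m=y_k+y_{m^*}. $$
It follows that $y_k=y_{k^*}=y_{k+l}$.

Since $l$ generates $G$, the number $y_k$ does not depend on $k\neq0$. By (\ref{unit}) it is zero. Thus $u$ is an isometry of $I$, which is the root lattice $A_{p-1}$. Every isometry of this lattice is, up to sign, a permutation of the coordinates. The map $u$ commutes with the translations of $G$, so this permutation is itself a translation. Therefore $u_k=\pm\zeta^{jk}$ for a fixed sign and a fixed $j$, and
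$$ u_ku_lu_m=u_{k+l+m} $$
for every admissible triple.

\emph{Step 3: recovery of $\sigma$.}
Now (\ref{comparison}) and (\ref{symmetry}) say that $\Theta(k,l)-t\,\Theta'(k,l)$ does not depend on $k$. It is symmetric in $k$ and $l$. Since $p\geq5$, any two non-zero elements of $G$ are joined by a chain of non-zero elements in which consecutive terms have non-zero sum. So $\Theta-t\,\Theta'$ is a constant $E$. Testing on triples of characters, we obtain
$$ T_\sigma(a,b,c)-t\,T_{\sigma'}(a,b,c)=E\sum_ja_jb_jc_j\qquad\text{on } I_\C . $$
Take $a=b=e_{ij}$ and $c=e_{hh'}$, with $i,j,h,h'$ distinct. The right side is zero, and we find that $\sigma-t\sigma'$ has the same value on $\{i,j,h\}$ and on $\{i,j,h'\}$. Hence $\sigma-t\sigma'$ is constant on three-element subsets of $G$.

Each of $\sigma$ and $\sigma'$ takes both values $1$ and $-1$, because $q_1\neq\pm q_2$ and $q_1'\neq\pm q_2'$. So the constant is zero and $t=\pm1$. By Lemma \ref{orders}, $L$ and $L'$ are homeomorphic.
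\end{proof}

\section{Prime manifolds}

In this section manifolds are closed, connected, orientable and three-dimensional. We use two consequences of geometrization. A manifold with finite cyclic fundamental group is a lens space or $S^3$. Two prime manifolds with isomorphic fundamental groups are homeomorphic unless they are lens spaces \cite[Theorem 2.1.2]{AFW}.

Let $\pi=\pi_1M$. Then $\pi_1F_n(M)=\pi^n$. It remains to recover $\pi$ itself. For infinite $\pi$ we do not try to cancel in an isomorphism $\pi^n\cong\pi'^{\,n}$, and we use the second homotopy group instead.

\subsection{Meridians}

Let $M$ be aspherical. The universal cover of $F_n(M)$ is the complement, in the contractible manifold $\tilde M^n$, of the connected submanifolds $x_s=gx_r$, for $r<s$ and $g\in\pi$. Their meridians $t_{rs}(g)$ form a basis of $\pi_2F_n(M)$, and $\pi^n$ permutes this basis. The orbits correspond to the pairs $r<s$. The stabilizer of $t_{rs}(g)$ is
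$$ \{\gamma\in\pi^n\mid\gamma_s=g\gamma_rg^{-1}\}\cong\pi^{n-1}. $$

\begin{lemma}\label{meridians}
Let $M$ and $N$ be aspherical. A homotopy equivalence between $F_n(M)$ and $F_n(N)$ matches the two bases of meridians up to signs.
\end{lemma}

\begin{proof}
Use the equivalence to identify the fundamental groups with a group $\Gamma$ and the second homotopy groups with a $\Gamma$-module $P$. Let $A\subset\pi$ be the subgroup of elements with finitely many conjugates. Since $\pi$ is torsion-free, $A$ is torsion-free and abelian \cite{Ne}. The group $B=A^n$ consists of the elements of $\Gamma$ with finitely many conjugates, so it is the same for $M$ and for $N$.

Let $t'$ be a meridian for $N$, and expand it in the meridians for $M$. A subgroup of finite index in the stabilizer of $t'$ fixes each meridian in this expansion. All the stabilizers are fundamental groups of closed aspherical manifolds of dimension $3(n-1)$. So this subgroup has finite index in the stabilizer of each of these meridians.

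The stabilizers of $t_{rs}(g)$ and $t_{r's'}(g')$ are commensurable only if $(r,s)=(r',s')$ and $g^{-1}g'\in A$. Hence $t'\in\Z[B]\,t$ for some meridian $t$ of $M$, and $\Z[B]\,t\cong\Z[A]$.

The submodule $\Z[B]\,t'$ is spanned by a $B$-orbit in the basis for $N$. It is therefore a direct summand of the $B$-module $P$, and hence of $\Z[B]\,t$. So it is a non-zero ideal of the domain $\Z[A]$ that is a direct summand, and it must be the whole ring. The units of $\Z[A]$ are the elements $\pm a$ with $a\in A$. Thus $\pm t'$ is a meridian for $M$.
\end{proof}

\subsection{Classification}

\begin{theorem}\label{prime}
Let $M$ and $N$ be closed orientable three-manifolds, with $M$ prime. If $F_n(M)$ is homotopy equivalent to $F_n(N)$ for some $n\geq2$, then $M$ and $N$ are homeomorphic.
\end{theorem}

\begin{proof}
Let $\pi'=\pi_1N$, so that $\pi^n\cong\pi'^{\,n}$. If $\pi$ is finite, then $\pi\cong\pi'$ by the Krull-Schmidt theorem, and $N$ is prime. The result follows from Theorem \ref{main} when $\pi$ is cyclic, and from \cite[Theorem 2.1.2]{AFW} otherwise. If $M=S^1\times S^2$, then $\pi'\cong\Z$ and $N=S^1\times S^2$.

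In the remaining case $M$ is aspherical, and $\pi'$ is infinite. The universal cover of $F_n(N)$ is an iterated fibration of $n$ non-compact simply connected three-manifolds. Each of them has the homotopy type of a wedge of $2$-spheres. The first is $\tilde N$, and the others are punctured, so they are not contractible. Hence the homology of this cover in degree $2n$ vanishes exactly when $\pi_2N=0$. The same holds for $M$, and it follows that $N$ is aspherical.

The common stabilizer of the meridians $t'_{12}(1),\dots,t'_{1n}(1)$ for $N$ is the diagonal copy of $\pi'$. By Lemma \ref{meridians}, these classes are, up to sign, meridians for $M$ in $n-1$ different orbits. They define a graph with $n-1$ edges on the vertices $1,\dots,n$, and their common stabilizer is a direct product over the components of this graph. At least one component is a tree, and it contributes a factor isomorphic to $\pi$. Thus $\pi'\cong\pi\times K$ for some group $K$.

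If $K$ were non-trivial, the torsion-free group $\pi'$ would contain $\pi\times\Z$, which has cohomological dimension four. So $\pi'\cong\pi$, and $M$ and $N$ are homeomorphic by \cite[Theorem 2.1.2]{AFW}.
\end{proof}

\end{document}
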